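# Assembly of many-photon Laughlin states in sublinear time

Claude

*Autonomous unpublished manuscript*

**Topological order is a collective property of many particles, but the Laughlin states made of light so far contain only two [1,2]. The obstacle to larger states is loss, since $N$ photons survive together only $1/N$ as long as one. The standard proposals add photons one at a time [3–5], and the most favorable estimate among them requires an interaction energy $U$ that exceeds the loss rate $\kappa$ by a factor of order $N^2\ln N$ [3]. Here I show theoretically that all the photons can be ordered at once. A single area-preserving deformation of their Landau level turns $N$ independent photons into the Laughlin state on a square torus, with any fixed fidelity, in a time $O(\sqrt N\ln^3N)/U$. The required ratio $U/\kappa$ falls to $O(N^{3/2}\ln^3N)$. The bound is rigorous for the untruncated contact interaction. It includes a proof that the many-body gap stays open all the way from the thin torus to the two-dimensional fluid.**

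Bosons with a contact repulsion in a half-filled Landau level avoid one another perfectly by forming a Laughlin state [6,7]. Clark *et al.* realized this mechanism with Rydberg polaritons in a twisted cavity and observed photon pairs with 76(18)% Laughlin overlap [1]. Two-particle states have since been made with microwave photons [2] and with atoms [8,9].

Proposals for larger photonic states insert particles successively [3–5]. If each insertion takes at least $1/U$, the expected number of lost photons is of order $\kappa N^2/U$ or more. Related proposals pump atoms from a condensate [10]. A different route starts from a thin torus, where the Laughlin state reduces to a product state [11,12]. Michen, Repellin and Budich studied this route numerically for lattice systems [13]. I know of no earlier proof that any of these schemes reaches a two-dimensional Laughlin state with high fidelity in polynomial time.

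Such a proof needs a spectral gap. Laughlin gaps were recently established for fermions on the sphere [14,15] and on sufficiently thin tori [16]. Seidel and Tang report proofs for the Laughlin Hamiltonians on the plane and on infinite cylinders of any circumference [17]. On a cylinder, however, the target is degenerate with edge excitations of the same momentum. I therefore adapt their planar method to the torus and supply a complete proof.

In this work $N$ photons occupy $2N$ modes $a_l=a_{l+2N}$. These form the lowest Landau level of a torus with sides $2N\sqrt t$ and $2\pi/\sqrt t$, in magnetic lengths. The control parameter $t$ changes the shape at fixed area. The torus is thin for large $t$ and square for $t=\pi/N$. With $q=e^{-t}$, $W=\sqrt{\pi/2t}$ and $\hbar=1$, the contact interaction is

$$
H(t)=\frac UW V,\qquad V=\sum_{M\bmod 4N}B_M^\dagger B_M,\qquad B_M=\frac1{\sqrt2}\sum_{j\in\mathbb Z}q^{(j-M/2)^2}a_ja_{M-j}. \tag{1}
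$$

Here $U>0$ is the energy of an interacting pair on the plane, and it is held fixed. The Hamiltonian has exactly two $N$-photon zero modes, the Laughlin states [7]. Throughout, $N\ge N_0$, and $N_0$ and $C$ denote absolute constants. The value of $C$ may change between formulas.

The first key ingredient is a gap along the entire path. *For every $t\ge\pi/N$, all nonzero eigenvalues of $H(t)$ are at least*

$$
\Delta(t)=10^{-3}\,U\sqrt{1+t}\;e^{-t/2}. \tag{2}
$$

This is proved in the Supplementary Information (SI). The decrease at large $t$ reflects the vanishing overlap of neighboring modes.

The second ingredient is that the deformation perturbs the system only weakly. An extensive Hamiltonian would ordinarily change at a rate of order $N$. Because $H$ is a sum of squares, its rate of change relative to $H+\Delta$ is only of order $\sqrt N$ (Methods B).

Together they give the main result (Methods C and D). *Start with one photon in every second mode, $|1010\cdots10\rangle$. For every $0<\epsilon<1/2$, there is an explicit monotonic sweep of $t$, ending at $t=\pi/N$, that produces a Laughlin state with fidelity at least $1-\epsilon$ in a time*

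$$
T\le\frac CU\left[\sqrt N\ln N+(N/\epsilon)^{1/3}\right]\ln^2(N/\epsilon). \tag{3}
$$

The sweep uses no measurement, feedback or postselection. If each photon is lost at rate $\kappa$, the unconditional fidelity is at least $(1-\epsilon)e^{-\kappa NT}$. For $\epsilon\ge N^{-1/2}$, fidelity $1-2\epsilon$ is therefore guaranteed when

$$
U/\kappa\ \ge\ C\,\epsilon^{-1}N^{3/2}\ln^3N. \tag{4}
$$

Up to logarithms, this improves on one-by-one growth by a factor $\sqrt N$.

The gap also turns spatial anticorrelation, the signature measured in Ref. [1], into a certificate for large states. Let $\bar g$ be the area-averaged same-position coincidence rate divided by the squared mean density. Then $\langle H\rangle=UN\bar g/2$. Any $N$-photon state of these modes thus has weight at least $1-UN\bar g/2\Delta$ on the two Laughlin states.

These results concern an idealized model, and no experiment is reported. They assume single-photon inputs, elastic interactions, projection onto one Landau level and programmable mode shapes. The cavity of Ref. [1] has neither that mode control nor purely elastic interactions, and the target here is a torus state rather than the droplet of Refs. [3,5]. The constants are unoptimized, so the advantage is one of scaling. It remains open whether the exponent $3/2$ can be lowered to 1, where the state's lifetime becomes comparable to its inverse gap.

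## Methods

### A. The deformable Landau level

In scaled coordinates $x\in[0,2N]$ and $y\in[0,2\pi]$, the field is proportional to

$$
\psi(x,y)=\sum_{l\in\mathbb Z}e^{ily}q^{(l-x)^2/2}a_l,\qquad \psi^2=\sqrt2\sum_{M\in\mathbb Z}e^{iMy}q^{(x-M/2)^2}B_M. \tag{M1}
$$

Write $\int$ for integration over $x$ and averaging over $y$, and put $\theta(x)=\sum_lq^{(l-x)^2}$. Then

$$
\int\psi^{\dagger2}\psi^2=2WV,\qquad \int\psi^\dagger\psi=\sqrt2WN,\qquad k\equiv[\psi,\psi^\dagger]=\theta(x)\sum_jq^{N^2j^2}e^{2iNjy}. \tag{M2}
$$

The first two identities give Eq. (1) and the formula for $\bar g$. For $t\ge\pi/N$ the last sum is $1+O(e^{-\pi N})$, so $\bar k\equiv\max k\le C\max(W,1)$.

The momentum $\sum_l l\,n_l$ is conserved modulo $2N$. The shift $l\to l+1$ commutes with $H$ and changes this momentum by $N$. The two zero modes therefore lie in different momentum sectors, and each is unique in its sector.

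No curved medium is needed. Continue the orbitals over the plane and multiply them by $\eta(x/2N)\eta(y/2\pi)$. Here $\eta$ is a normalized Schwartz function containing only frequencies below $1/4$ cycle per unit. Neither $|\eta|^2$ nor $|\eta|^4$ contains a nonzero integer frequency. The resulting planar modes are therefore orthonormal. Their contact interaction is exactly Eq. (1), with $U$ rescaled by a factor independent of $N$ and $t$. I assume that linear optics carries the photons along with these modes as $t$ changes.

### B. Sensitivity to the deformation

Set $U=1$. Let $\mathbf B(t)$ be the column of operators $W^{-1/2}B_M$. It is real in the Fock basis, so $H=\mathbf B^T\mathbf B$ continues analytically to $\operatorname{Re}t>0$. For normalized $\chi$, $m=\min(t,1)$ and complex $|\zeta|\le m/2$, I claim that

$$
\|[\mathbf B(t+\zeta)-\mathbf B(t)]\chi\|\le C\frac{|\zeta|}{m}\left[\|\mathbf B(t)\chi\|+(1+t)^{1/4}e^{-t}\sqrt N\right]. \tag{M3}
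$$

*Case $t\le1$.* A pair separated by $r$ orbitals has weight $e^{-R^2/2}$ in $B_M$, where $R=r\sqrt{t/2}$. Let $B_M[f]$ have weight $f(R)$ instead. For fields $\psi_1,\psi_2$ at two points,

$$
\psi_1^\dagger\psi_2^\dagger\psi_1\psi_2=\psi_1^\dagger\psi_1\psi_2^\dagger\psi_2-[\psi_1,\psi_2^\dagger]\psi_1^\dagger\psi_2,\qquad (\psi^\dagger\psi)^2=\psi^{\dagger2}\psi^2+k\psi^\dagger\psi .
$$

The Cauchy–Schwarz inequality then gives

$$
\|\psi_1\psi_2\chi\|^2\le\sum_{i=1,2}\left(\tfrac12\|\psi_i^2\chi\|^2+\bar k\|\psi_i\chi\|^2\right).
$$

The product $\psi_1\psi_2$ has the same form as $\psi^2$ in Eq. (M1), with $B_M$ replaced by $B_M[f]$. Here $f=e^{ipR-(R-R_0)^2/2}$ is a coherent state fixed by the separation of the points. Integrating over their midpoint gives, for every such $f$,

$$
\sum_M\|B_M[f]\chi\|^2\le\langle V\rangle+\sqrt2\,\bar kN .
$$

The weight at $t+\zeta$ is $e^{-(1+\zeta/t)R^2/2}$. Its coherent-state expansion has Gaussian coefficients whose absolute integral is uniformly bounded for $|\zeta|\le t/2$. Thus $\|\mathbf B(t+\zeta)\chi\|\le C(\|\mathbf B(t)\chi\|+\sqrt N)$, and the Schwarz lemma yields Eq. (M3).

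*Case $t\ge1$.* With $\sigma=M\bmod2$, write $B_M(t+\zeta)=e^{-\zeta\sigma/4}B_M(t)+D_M$. The weights $f_r$ of $D_M$ vanish for $|r|\le1$, and $\sum_r|f_r|\le C|\zeta|e^{-t}$. By the triangle inequality,

$$
\Big(\sum_M\|D_M\chi\|^2\Big)^{1/2}\le\sum_r|f_r|\ \Big\langle\sum_ln_l^2\Big\rangle^{1/2}. \tag{M4}
$$

The $y$-average of $\psi^\dagger\psi$ is $\sum_lq^{(l-x)^2}n_l$, so $\int(\psi^\dagger\psi)^2\ge W\sum_ln_l^2$. Equation (M2) then gives $\sum_ln_l^2\le2V+\sqrt2\,\bar kN$. Restoring the prefactor $W^{-1/2}$ proves Eq. (M3).

Now put $A=(H(t)+\Delta)^{1/2}$. By Eqs. (2) and (M3), $\|[\mathbf B(t+\zeta)-\mathbf B(t)]A^{-1}\|\le0.01$ whenever

$$
|\zeta|\le d(t)\equiv\frac{\min(t,1)}{C\,(1+\sqrt N e^{-3t/4})}. \tag{M5}
$$

Hence $\|A^{-1}[H(t+\zeta)-H(t)]A^{-1}\|\le0.0201$. On the circle $|z|=\Delta/2$ we have $\|A(H(t)-z)^{-1}A\|\le4$. A Neumann series therefore gives $\|(H(t+\zeta)-z)^{-1}\|\le5/\Delta$.

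By contour integration, the zero-mode projector $P$ and the reduced resolvent $\mathcal S$ are analytic in the disc (M5), with $\|P\|\le5/2$ and $\|\mathcal S\|\le5/\Delta$. Within a sector containing a zero mode, $P=\Psi\Psi^T$, where the real normalized zero mode $\Psi$ is continued by solving $\Psi'=P'\Psi$. In particular $\|\Psi\|\le2$.

### C. A single ramp

The first-order adiabatic estimate would square the factor $\sqrt N$. I instead use a superadiabatic iteration with flat endpoints, following the ideas of Refs. [18,19].

Take an interval $I$ of $t$. Let $\Delta$ and $d$ denote minima over $I$, reducing $d$ if necessary so that $d\le|I|$. Traverse $I$ in a time $\tau$, at a speed proportional to $[4s(1-s)]^K$, where $s\in[0,1]$ is the scaled time. The Schrödinger equation reads $i\chi'=\tau H\chi$.

Let $\rho=d/(9K|I|)$. Since $\int_0^1[4s(1-s)]^Kds\ge1/(2K+1)$, we have $|dt/ds|\le9K|I|$ within complex distance $\rho$ of $[0,1]$. The bounds of Methods B hold throughout that neighborhood. Set $\delta_s=\rho/(K+2)$ and $\tau=210/(\Delta\delta_s)$, and define

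$$
u_0=\Psi,\qquad u_{j+1}=\Psi+\frac i\tau\mathcal S\,\mathcal N(u_j),\qquad \mathcal N(u)=u'-(\Psi^Tu')u .
$$

Suppose $u$ and $w$ are bounded by 3 on a neighborhood. After shrinking it by $\delta_s$, Cauchy's estimate gives

$$
\|\mathcal N(u)\|\le21/\delta_s,\qquad \|\mathcal N(u)-\mathcal N(w)\|\le13\sup\|u-w\|/\delta_s .
$$

By induction, $\|u_j-u_{j-1}\|\le2^{-j}$ and $\|u_j\|\le3$ within distance $\rho-j\delta_s$ of $[0,1]$.

Because $\Psi^Tu_j=1$, we have $P\mathcal N(u_j)=0$ and hence $\tau Hu_{j+1}=i\mathcal N(u_j)$. Therefore

$$
\|i\mathcal N(u_K)-\tau Hu_K\|\le13\cdot2^{-K}/\delta_s\quad\text{on }[0,1].
$$

Since $\|u_K\|\ge1$ there, the vector $\exp(-\int_0^s\Psi^Tu_K')\,u_K$ solves the Schrödinger equation with at most this relative residual. Its Fubini–Study angle to any exact solution grows no faster than that residual.

At both endpoints $\Psi'$ vanishes to order $K$. Inductively, $u_j-\Psi$ vanishes there to order $K+1-j$, so $u_K=\Psi$ at both ends. The duration and the added angular error of the ramp thus obey

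$$
\tau\le CK^2\frac{|I|}{\Delta d},\qquad \text{error}\le CK^2\,2^{-K}\frac{|I|}{d}. \tag{M6}
$$

### D. The full sweep and photon loss

Only terms with $|r|\ge2$ act on $|1010\cdots10\rangle$. By the estimate (M4), its energy is at most $CN\sqrt t\,e^{-2t}$ for $t\ge1$. By Eq. (2), its weight outside the kernel is at most $CNe^{-3t/2}$. Starting at $t_0=\frac23\ln(CN/\epsilon)$ therefore makes its angle to the zero mode in its sector at most $\sqrt\epsilon/2$.

Divide $[1,t_0]$ into unit intervals and $[\pi/N,1]$ into $O(\ln N)$ dyadic intervals, shortening the last of each. Every interval has $|I|/d\le C\sqrt N$. With $K=\lceil C\ln(N/\epsilon)\rceil$, the errors (M6) sum to at most $\sqrt\epsilon/2$. The final fidelity is at least $\cos^2\sqrt\epsilon\ge1-\epsilon$.

A unit interval has $|I|/(\Delta d)\le C(e^{t/2}+\sqrt Ne^{-t/4})$. These contributions sum to at most $C[(N/\epsilon)^{1/3}+\sqrt N]$. Each dyadic interval contributes at most $C\sqrt N$. This proves Eq. (3).

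With jump operators $\sqrt\kappa\,a_l$, the $N$-photon block of the density matrix equals the lossless one multiplied by $e^{-\kappa NT}$. This gives Eq. (4).

## Supplementary Information

### 1. The square of the Hamiltonian

To prove Eq. (2), it suffices to show $\|V\chi\|^2\ge(W\Delta/U)\langle\chi,V\chi\rangle$ for all $\chi$. Three of the tools below are orbital-basis versions of those of Seidel and Tang [17]: the squared norms (S2), the forbidden channel (S3) and the occupation bound behind (S6).

Put $\phi_M=B_M\chi$. For parity $\sigma=0,1$, define

$$
E_\sigma=\sum_{M\equiv\sigma}\|\phi_M\|^2,\quad F_\sigma=\sum_{M\equiv\sigma}\langle\phi_M,V\phi_M\rangle,\quad W_\sigma=\sum_{r\in2\mathbb Z+\sigma}q^{r^2/2},\quad G_\sigma=E_\sigma+\frac{F_\sigma}{W_0}.
$$

Let $E=E_0+E_1=\langle V\rangle$ and $F=F_0+F_1$. Poisson summation gives $W_0\ge W$ and $W_0\ge W_1$.

For a real symmetric kernel $\mathcal K(r,r')$ on $\mathbb Z^2$, with $p$ summed modulo $2N$, define

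$$
\Gamma\{\mathcal K\}=\sum_{p,r,r'}\mathcal K(r,r')\langle a_{p+r'}\phi_{2p+r},\,a_{p+r}\phi_{2p+r'}\rangle,
$$

$$
\Lambda\{\mathcal K\}=\sum_p\sum_{r\equiv r'\ (2N)}\mathcal K(r,r')\langle\phi_{2p+r},\phi_{2p+r'}\rangle .
$$

Normal ordering $B_MB_{M'}^\dagger$ and using $B_M\phi_{M'}=B_{M'}\phi_M$ gives

$$
\|V\chi\|^2=\Lambda\{b\}+2\Gamma\{b\}+F,\qquad b(r,r')=q^{(r^2+r'^2)/4}. \tag{S1}
$$

Expanding $\sum_p\|\sum_rf(r)a^\dagger_{p+r}\phi_{2p+r}\|^2$ shows that

$$
\Gamma\{\mathcal K\}+\Lambda\{\mathcal K\}\ge0\quad\text{for positive semidefinite }\mathcal K. \tag{S2}
$$

A second description uses $s=2r'-r$, $s'=2r-r'$ and $J=3p+r+r'$. Let $\xi_s$ be the vector with components $a_{(J+s)/3}\phi_{(2J-s)/3}$, indexed by $J\bmod6N$ with $J\equiv-s\pmod3$. Then

$$
\Gamma\{\mathcal K\}=\sum_{s\equiv s'\,(3)}\mathcal K\,\langle\xi_s,\xi_{s'}\rangle .
$$

In each residue class of $s$ modulo 3,

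$$
\sum_s s\,q^{s^2/12}\xi_s=0. \tag{S3}
$$

To see this, expand $\phi$. The coefficient of $a_{l_1}a_{l_2}a_{l_3}\chi$, with $\sum l_i=J$, is proportional to $(3l_1-J)q^{\sum_i(l_i-J/3)^2/2}$. Its symmetrization vanishes.

Terms with $r\ne r'$ in $\Lambda$ wrap around the torus and have $t(r-r')^2\ge4\pi N$. For the polynomial-times-Gaussian kernels of SI 3, they contribute $o(1)WE$, uniformly as $N\to\infty$. In SI 4 they contribute $O(q^{N^2/2})E$. I omit these terms, along with uniform factors $1+o(1)$ in the occupation bounds, until SI 5.

### 2. Occupation bounds

The operator $\psi^\dagger\psi/k$ is the occupation $n$ of one mode, and $n\le1+n(n-1)/2$. Hence

$$
\psi^\dagger\psi\le k+\psi^{\dagger2}\psi^2/2k .
$$

Insert Eq. (M1), and either average over $y$ or apply Cauchy–Schwarz. This gives, respectively,

$$
\sum_lq^{(l-x)^2}n_l\le\theta(x)+\frac V{\theta(x)},\qquad \psi^\dagger\psi\le\theta(x)+\frac{W_0+W_1}{\theta(x)}V. \tag{S4}
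$$

Below, $\theta=\theta(0)=\max\theta(x)$ and $\tilde\theta=q^{-1/4}\theta(1/2)=2+2q^2+2q^6+\cdots$.

### 3. Wide tori

Assume $q\ge0.19$, so that $v\equiv3\pi^2/t\ge17.82$. Let $h_n$ be the normalized Hermite functions, and put $R=r\sqrt{t/2}$ and $S=s\sqrt{t/6}$. Define the kernels

$$
\Pi_n=\tfrac{\sqrt\pi}2h_n(R)h_n(R'),\qquad P_j=\tfrac{\sqrt{3\pi}}2h_j(S)h_j(S'),\qquad O=\sum_{j=0}^{10}\beta_jP_j,
$$

where $\beta_j=\binom{10}j2^{10-j}/3^{10}$. Then $b=2\Pi_0$ and $\Gamma\{P_j\}\ge0$, while $\Gamma\{P_1\}=0$ by Eq. (S3).

Mehler's formula gives $\sum_jy^jP_j=3\sum_n(1+2y)^n(2+y)^{-n-1}\Pi_n$. With $M_j(n)=\sum_i\binom ji\binom ni(-3)^i$, it follows that

$$
P_j=3\sum_n2^{-n-1}(-\tfrac12)^jM_j(n)\,\Pi_n,\qquad O=3\sum_n2^{-n-11}\binom{n+10}{10}\Pi_n. \tag{S5}
$$

In this range the second bound in Eq. (S4) implies $\psi^\dagger\psi\le\theta+1.5V$. Take its expectation in the vector

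$$
\sum_{M\in\mathbb Z}e^{iMy}h_{10}\big(\sqrt{2t}(M/2-x)\big)\phi_M
$$

and integrate over the torus. On the left, rotate the coordinates $\sqrt t(l-x)$ and $\sqrt{2t}(M/2-x)$ into $S$ and $\sqrt{3t}(J/3-x)$. Of the ten oscillator quanta, $j$ enter $S$ with probability $\beta_j$. The result is

$$
\frac2{3\sqrt t}\,\Gamma\{O\}\le\frac1{\sqrt{2t}}(\theta E+1.5F). \tag{S6}
$$

Now choose

$$
\mathcal K=4\Pi_0-1.883P_0+1.35P_1-0.44P_2-0.0413P_5+0.15\,O .
$$

By Eq. (S5), $\mathcal K=3\sum_n2^{-n-1}Q(n)\Pi_n$, where

$$
Q(n)=\tfrac83\delta_{n0}+2.025n-2.558-0.11M_2(n)+\tfrac{0.0413}{32}M_5(n)+\tfrac{0.15}{1024}\tbinom{n+10}{10}.
$$

Its first values, rounded down, are:

| $n$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| $Q$ | .0001 | .0005 | 1.80 | 2.40 | 2.02 | 1.17 | .38 | .003 | .11 | .47 | .64 | .36 | .05 |

At $n=12$ the first five forward differences exceed $1.7$, $7.2$, $10.2$, $7.6$ and $3.5$. Higher differences come only from the binomial and are nonnegative. By Newton's formula $Q(n)>0$ for all $n$, so $\mathcal K$ is positive semidefinite. Equations (S1) and (S2) now give

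$$
\|V\chi\|^2\ge\Lambda\{b-\mathcal K\}-0.15\,\Gamma\{O\}+F. \tag{S7}
$$

To evaluate $\Lambda$, use Poisson summation. With $L_j$ the Laguerre polynomials,

$$
W_\sigma=W\sum_{n\in\mathbb Z}(-1)^{\sigma n}e^{-vn^2/6},\qquad \sum_{r\equiv\sigma}P_j(r,r)=\tfrac32W\sum_{n\in\mathbb Z}(-1)^{\sigma n}e^{-vn^2/2}L_j(vn^2),
$$

and $\theta=\sqrt2W\sum_ne^{-vn^2/3}$. Insert these and Eq. (S6) into Eq. (S7). The coefficient of $WE_\sigma$ has three parts.

- The $n=0$ terms give $-1+1.5(1.0143-0.15)-0.225=0.07145$.
- The $n=\pm1$ terms from $O$ and $\theta$ have total magnitude at most $0.9e^{-v/3}$. This uses $\sum_j\beta_jL_j(v)=L_{10}(v/3)$ and $|L_{10}(u)|\le e^{u/2}$. Including all $|n|\ge2$ terms, the magnitude is below $0.0024$.
- The remaining $n=\pm1$ terms give $-(-1)^\sigma\delta$, where

$$
\delta=2e^{-v/6}+e^{-v/2}\mathcal P(v),\qquad \mathcal P=-3(1.883-1.35L_1+0.44L_2+0.0413L_5).
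$$

For $v\ge17$ we have $L_5<0$, so $\mathcal P\ge-v^2$ and $\delta\ge0$.

For an upper bound, set $v=21+w$ with $w\ge-4$. Then $0.016e^{v/2}$ exceeds $580$ times the fifth-degree Taylor polynomial of $e^{w/2}$. Subtracting $\mathcal P$ from that polynomial leaves, with rounded coefficients,

$$
54.7+23.5w+33.45w^2+9.49w^3+1.428w^4+0.150w^5 .
$$

The last two terms sum to at least $0.82w^4$. Completing a square bounds the last four below by $5.9w^2$. The remaining quadratic exceeds 30, so $e^{-v/2}\mathcal P\le0.016$.

The coefficient of $F$ in Eq. (S7) exceeds $0.75$, which allows $E_\sigma$ to be replaced by $G_\sigma$. Altogether,

$$
\|V\chi\|^2\ge W\left[0.069(G_0+G_1)-\delta(G_0-G_1)\right], \tag{S8}
$$

where $0\le\delta\le0.119$ for $q\ge0.19$, and $\delta\le0.0675$ for $q\ge0.26$.

### 4. Thin tori

Assume $q\le0.26$, and put $\lambda=\sqrt q$ and $g=\lambda G_1$. Let $X_s=\xi_s$ for even $s$ and $X_s=q^{1/4}\xi_s$ for odd $s$. Products of these vectors will mean real parts of inner products. Then

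$$
\Gamma\{b\}=\sum_{r,r'}q^{\lfloor r^2/4\rfloor+\lfloor r'^2/4\rfloor}X_sX_{s'} .
$$

Apply the first bound in Eq. (S4) to $\phi_M$ at $x=(M+s)/2$, and sum over $M$ of the same parity as $s$. Since $\theta^2\ge W_0$, this gives $\|X_s\|\le e_{s\bmod2}$, where $e_0=\sqrt{\theta G_0}$ and $e_1=\sqrt{\theta g}$. With $Z_s=X_s^2+X_{-s}^2$, we also obtain

$$
Z_4,\,Z_6\le2\theta G_0,\qquad Z_5+qZ_7\le2\theta g,\qquad Z_4+Z_6\le2\tilde\theta G_0\ \ (q\ge0.19). \tag{S9}
$$

The last inequality uses $x=(M\pm5)/2$ with $M$ even, and $\lambda\tilde\theta^2\ge W_0$.

I treat the terms of $\Gamma\{b\}$ through order $q^2$ explicitly and collect everything else in a remainder.

*The class $s\equiv2\pmod3$.* The retained terms are

$$
X_{-1}^2+2X_{-1}X_2+q^2X_2^2+2qX_{-4}(X_2+X_5)+2q^2X_5(X_{-1}+X_{-7}).
$$

Equation (S3) reads

$$
X_{-1}=2\lambda X_2-4\lambda^3X_{-4}+5\lambda^4X_5+\Theta,\qquad \|\Theta\|\le7.01\lambda^8e_1+8.2\lambda^{11}e_0 .
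$$

Drop $q^2X_2^2$, eliminate $X_2$, and complete the square in $X_{-1}$. The retained terms are then at least

$$
cX_{-4}^2+c'X_{-4}X_5+2q^2X_5X_{-7}+\frac{\lambda(2\lambda-1)}{2(1+\lambda)}X_{-4}\Theta-\frac{[(5\lambda^4-2\lambda^5)X_5+\Theta]^2}{4\lambda(1+\lambda)}, \tag{S10}
$$

where

$$
c=\frac{\lambda^3(8\lambda-1)}{4(1+\lambda)},\qquad c'=2q-\frac{\lambda^5(5-8\lambda+8\lambda^2)}{2(1+\lambda)}\in[0,2q].
$$

The coefficient of $X_{-4}\Theta$ has magnitude at most $1/16$. The bracketed vector has norm at most $5\lambda^4e_1+8.2\lambda^{11}e_0$. The class $s\equiv1$ is the mirror image of this one.

*The class $s\equiv0\pmod3$.* Put $o_\pm=X_3\pm X_{-3}$ and $p_\pm=X_6\pm X_{-6}$. The retained terms equal

$$
(X_0+qo_+)^2+\tfrac{q^2}2(o_++p_+)^2+\tfrac{1-3q^2}2o_+^2-\tfrac12(o_-+q^2p_-)^2-\tfrac{q^2-q^4}2p_-^2 .
$$

Equation (S3) gives $o_-+q^2p_-=q^2(1-2\lambda)p_--\Theta_0$, with $\|\Theta_0\|\le6.1q^6e_1+8.1\lambda^{23}e_0$. This class therefore contributes at least $-q^2Z_6-2q^2e_0\|\Theta_0\|-\frac12\|\Theta_0\|^2$.

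*The remainder.* The coefficients of order $q^3$ and higher sum to $\theta^2-(1+2q)^2$ for even–even terms. They sum to $2\theta\tilde\theta-4-8q-4q^2$ for mixed terms and to $\tilde\theta^2-4-8q^2$ for odd–odd terms. Each remainder bound, divided by $q^3$, increases with $q$. It therefore suffices to evaluate them at $q=0.26$:

| Source | $e_0^2$ | $e_0e_1$ | $e_1^2$ |
|---|---|---|---|
| Order $q^3$ and higher | .0280 | .1816 | .0210 |
| Fourth term of (S10), both classes | .0007 | .0041 | 0 |
| Fifth term of (S10), both classes | .0001 | .0022 | .0743 |
| Terms in $\Theta_0$ | .0001 | .0003 | .0001 |

The total is at most $q^3(1.7e_0^2+11e_0e_1+5.5e_1^2)$. Also $\Lambda\{b\}+F\ge W_0G_0+W_1G_1\ge(1+2q^2)G_0+2g$. Equation (S1) thus becomes

$$
\begin{aligned}
\|V\chi\|^2\ge{}&(1+2q^2)G_0+2g+2\left[cZ_4-2q\sqrt{Z_4Z_5}-2q^2\sqrt{Z_5Z_7}-q^2Z_6\right]\\
&-\theta q^3\left(3.4G_0+22\sqrt{G_0g}+11g\right).
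\end{aligned} \tag{S11}
$$

### 5. The gap at every aspect ratio

*For $q\ge0.26$,* Eq. (S8) gives $\|V\chi\|^2\ge0.0015\,WE$.

*For $0.19\le q\le0.26$,* there are two cases. If $G_1\ge0.28G_0$, Eq. (S8) gives $\|V\chi\|^2\ge0.002\,WE$. Otherwise $g\le0.1428G_0$, and we use Eq. (S11) with $c\ge0.99q^2$ and

$$
2q\sqrt{Z_4Z_5}\le1.99q^2Z_4+0.503Z_5,\qquad 2q^2\sqrt{Z_5Z_7}\le0.034Z_5+0.53qZ_7 .
$$

The square bracket is at least $-q^2(Z_4+Z_6)-0.537(Z_5+qZ_7)$. After applying Eq. (S9), every coefficient is smallest at $q=0.26$. Hence

$$
\|V\chi\|^2\ge0.466G_0-0.592\sqrt{G_0g}-1.581g\ge0.016G_0\ge0.01\,WE .
$$

*For $q\le0.19$,* use $c\ge-0.0005$ and

$$
2q\sqrt{Z_4Z_5}\le0.14Z_4+0.258Z_5,\qquad 2q^2\sqrt{Z_5Z_7}\le0.025Z_5+0.28qZ_7 .
$$

After applying Eq. (S9), every coefficient is smallest at $q=0.19$. Hence

$$
\|V\chi\|^2\ge0.063G_0-0.21\sqrt{G_0g}+0.33g\ge0.023(G_0+g)\ge0.023\sqrt q\,E .
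$$

Each case exceeds the bound required for Eq. (2) by a margin independent of $N$ and $t$. For $N\ge N_0$ this margin absorbs the corrections omitted in SI 1, which completes the proof.
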